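# Quadratic Probing Takes Θ(1/ε) Probes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the conjecture that quadratic probing has expected insertion time $O(1/\varepsilon)$ at load factor $1-\varepsilon$. The result holds for every table size $n$ and every $\varepsilon\ge n^{-1/2+\delta}$, where $\delta>0$ is any constant. It covers both square and triangular offsets. We also show that the number of probes has second moment $O(1/\varepsilon^2)$, and that the average successful search takes $\Theta(\log(2/\varepsilon))$ probes. The main new tool is a transference theorem for sub-Gaussian random measures. It shows that the covariances between free slots are nearly orthogonal to every bounded function with small Fourier transform.

## 1. Introduction

A table has slots $\mathbb Z_n$, and keys have independent uniform hash values. Fix integers $\alpha\ge1$ and $\beta\ge0$ of the same parity, and put
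$$r(i)=\frac{\alpha i^2+\beta i}{2}.$$
In *quadratic probing*, a key with hash $a$ examines $a+r(0),a+r(1),\dots$ modulo $n$ and takes the first free slot. The standard choices are $r(i)=i^2$ and $r(i)=i(i+1)/2$. As in [Hu+26b], a key that fails on its first $n$ probes then scans the table, so an insertion uses at most $2n$ probes. There are no deletions.

### Previous results

Maurer [Mau68] introduced quadratic probing to avoid the clustering of linear probing, whose insertions cost $\Theta(\varepsilon^{-2})$ at load $1-\varepsilon$ [Knu63]. The conjecture that quadratic probing costs $O(\varepsilon^{-1})$ goes back to Hopgood and Davenport [HD72]; see [Hu+26a, Hu+26b] for its history. The following bounds on the expected insertion cost were known.

- Kuszmaul and Xi [KX24] proved $O(1)$ up to load $0.089$. Guo, Pettie and Wan [GPW26a] raised this load to $0.3761$.
- For every fixed offset sequence, Zamir [Zam26] proved $O(\varepsilon^{-2}\log n)$, and Guo, Pettie and Wan [GPW26b] proved $O(\varepsilon^{-2})$.
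- The best bound for quadratic probing is due to Hu, Kuszmaul, Liang, Walzer, Yu and Zhou [Hu+26b]. They proved $\varepsilon^{-(1+o(1))}$ for $r(i)=i^2$, prime $n$ and $\varepsilon>1/\sqrt{\log n}$.

The same six authors [Hu+26a] also analyzed variants with randomized offsets and different insertion rules.

### The new result

**Theorem 1.** Fix $r$ as above and $0<\delta<1/2$. There is a constant $C$ with the following property. Let a table of any size $n$ contain $m=(1-\varepsilon)n$ keys, where $\varepsilon\ge n^{-1/2+\delta}$. Let $T$ be the number of probes made by the next insertion, or equivalently by an unsuccessful search. Then
$$\Pr[T>k]\le \frac{C}{(\varepsilon k)^3}\qquad(k\ge1),\tag{1}$$
and
$$\frac1{2\varepsilon}\le \mathbb E T\le\frac C\varepsilon,\qquad \mathbb E T^2\le\frac C{\varepsilon^2}.\tag{2}$$
Moreover, for each fixed $A$, with probability $1-O(n^{-A})$ none of the first $m+1$ insertions uses more than $n^\delta/\varepsilon$ probes.

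Averaging (2) over the insertions shows that a successful search for a random stored key costs $\Theta(\log(2/\varepsilon))$. This is the optimal order for schemes that put each key in the first free slot of its probe sequence [Yao85]. The second moment bound shows that an insertion touches an interval of expected length $O(\varepsilon^{-2})$. Thus, up to constants, quadratic probing has the probe count of uniform probing and the expected displacement of linear probing.

### Outline and sources of the ideas

We start from the framework of [Hu+26b]. After Poissonization, let $c(d)$ be the covariance between the events that slots $0$ and $d$ are free. Let
$$R_k(d)=\#\{(i,j):0\le j<i<k,\ r(i)-r(j)=d\}.$$
Hu et al. show that $c\ge0$ and $\sum_dc(d)\le1$, and they control the insertion time through $\sum_dc(d)R_k(d)$. They bound this sum by $\max_dR_k(d)=k^{o(1)}$. To remove that loss, we must show that $c$ does not concentrate on integers with many divisors. We do this in three steps.

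1. The number of free slots in any set has a sub-Gaussian upper tail (Section 2). The proof is an exponential-moment version of the argument in [GPW26b], which compares a covariance with the effect of changing the load.
2. This tail bound implies that $c$ is nearly orthogonal to bounded functions with small Fourier transform (Section 3). We use dense models [GT08], constructed by the minimax method [Gow10, RTTV08] and by sampling in the style of Croot and Sisask [CS10]. Chaining a sequence of such models avoids any logarithmic loss.
3. The function $R_k$ has a majorant that is a sum of such functions, with a convergent sum of errors (Section 4).

Sections 5 and 6 deduce Theorem 1.

**Notation.** Constants $C$ may change from line to line. Until Section 6 they depend only on $r$ and on any indicated subscripts. We write $x_+=\max(x,0)$. The number of divisors of $d$ is $\tau(d)$, and we use the standard bound $\tau(d)\le C_\eta d^\eta$ for every $\eta>0$. Note that
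$$i^2/2\le r(i)\le Ci^2,\qquad r(i)-r(j)\ge (i-j)^2/2\quad(i\ge j\ge0).$$

## 2. A Poisson table with a cutoff

Fix an integer $L\ge1$ with $100\,r(L)\le n$. In Sections 2–5, keys with each hash value arrive as independent Poisson processes of rate one. A key tries only the offsets $r(0),\dots,r(L-1)$, and is discarded if all these slots are occupied. Its *index* is $i$ if it is stored at offset $r(i)$, and is $L$ if it is discarded. No constant will depend on $L$.

Let $H_t$ be the set of free slots at time $t$, and let $\mathcal F_t$ be the history up to that time. The law of the process is translation invariant. Put $\rho(t)=\Pr[0\in H_t]>0$. Each arrival fills at most one slot, so
$$\rho(t)\ge1-t,\qquad 0\le\rho(s)-\rho(t)\le t-s\quad(s\le t).\tag{3}$$
Let $J_t$ be the index that a new key with hash $0$ would receive at time $t$.

### 2.1 Adding one key

For a function $F$ of the sequence of hashes arriving by time $t$, let $\nabla_{a,s}F$ be its change when an extra key with hash $a$ is added at time $s\le t$. We use two standard identities.

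First, if $F$ grows at most polynomially in the number of keys, then
$$\int_0^t\sum_a\mathbb E\nabla_{a,s}F\,ds=t\,\frac d{dt}\mathbb EF.\tag{4}$$
Indeed, let $\bar F_j$ be the mean of $F$ over uniform sequences of length $j$. Both sides equal $nt\,\mathbb E(\bar F_{M+1}-\bar F_M)$, where $M$ is Poisson with mean $nt$.

Second, for functions $F,G$ of $H_t$, the Poisson covariance identity [LP11] states that
$$\operatorname{Cov}(F,G)=\int_0^t\sum_a\mathbb E\Big[\mathbb E(\nabla_{a,s}F\mid\mathcal F_s)\,\mathbb E(\nabla_{a,s}G\mid\mathcal F_s)\Big]ds.\tag{5}$$
Here it is the usual covariance formula for two martingales of a finite Markov chain: an arrival at $(a,s)$ makes $\mathbb E(F\mid\mathcal F_s)$ jump by $\mathbb E(\nabla_{a,s}F\mid\mathcal F_{s})$, evaluated at the state just before the arrival.

For $\phi:\{0,\dots,L\}\to\mathbb R$, let $\Psi_\phi$ be the sum of $\phi(\text{index})$ over all keys arriving by time $t$. Then $\frac d{dt}\mathbb E\Psi_\phi=n\,\mathbb E\phi(J_t)$. By (4) and translation invariance,
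$$\int_0^t\mathbb E\nabla_{0,s}\Psi_\phi\,ds=t\,\mathbb E\phi(J_t).\tag{6}$$

The next lemma refines the basic coupling in [GPW26b].

**Lemma 2.** Adding a key at $(a,s)$ decreases no key's index. The set $H_t$ either stays the same or loses exactly one slot $Y_{a,s}$. In the latter case, $Y_{a,s}\equiv a+\nabla_{a,s}\Psi_r\pmod n$.

*Proof.* Run the original and augmented tables together. If the extra key is discarded, the tables agree. Otherwise it takes a slot $y=a+r(i)$. We call $y$ the *discrepancy*: it is free in the original table and occupied in the augmented one, and all other slots have the same status in both.

A later key behaves identically in the two tables unless it takes $y$ in the original table, say with index $i'$. Call this event a *move*. In the augmented table that key receives an index $i''>i'$. If $i''<L$, the discrepancy becomes $y+r(i'')-r(i')$. If $i''=L$, the free sets agree from then on. The lemma follows by induction. ∎

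### 2.2 Covariances

Fix $0<t\le1$. Let $|d|_n$ be the distance from $d$ to $0$ in $\mathbb Z_n$, and define
$$c(d)=\operatorname{Cov}(1_{0\in H_t},1_{d\in H_t}),\qquad \zeta(\ell)=\sum_{d\in\mathbb Z_n:\ |d|_n>\ell}c(d),\qquad X_s=\nabla_{0,s}\Psi_r\ge0.$$

**Lemma 3.**

(a) We have $c\ge0$ and $\sum_{d\in\mathbb Z_n}c(d)\le1$.

(b) For $\ell>0$,
$$\zeta(\ell)\le2\int_0^t\Pr[X_s>\ell]\,ds\le \frac{C\,\mathbb EJ_t^2}{\ell}.$$

(c) Suppose $F$ depends only on $H_t\cap S$, and $G$ only on $H_t\cap S'$. If each changes by at most $\kappa$ when one slot is filled, then
$$|\operatorname{Cov}(F,G)|\le\kappa^2\sum_{x\in S,\ y\in S'}c(x-y).$$

*Proof.* Put $K_{a,s}(y)=\Pr[Y_{a,s}=y\mid\mathcal F_s]$, a measure on $\mathbb Z_n$ of mass at most one. By (5) and translation invariance,
$$c(d)=\int_0^t\sum_a\mathbb E[K_{a,s}(0)K_{a,s}(d)]\,ds=\int_0^t\sum_y\mathbb E[K_{0,s}(y)K_{0,s}(y+d)]\,ds.\tag{7}$$
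This proves (a).

If $|d|_n>\ell$, at least one of $y,y+d$ lies outside $\{0,\dots,\lfloor\ell\rfloor\}$ modulo $n$. By Lemma 2, the expected $K_{0,s}$-mass outside that set is at most $\Pr[X_s>\ell]$. This gives the first inequality of (b). The second follows from Markov's inequality and (6) with $\phi=r$.

For (c), we have $|\mathbb E(\nabla_{a,s}F\mid\mathcal F_s)|\le\kappa K_{a,s}(S)$, and likewise for $G$. Substitute into (5) and use (7). ∎

### 2.3 Exponential moments

**Lemma 4.** Let $\chi\in\{-1,1\}$. Let $F$ be a function on subsets of $\mathbb Z_n$ such that filling one free slot always changes $\chi F$ by an amount in $[0,1]$. Then for $t>0$ and $\lambda\ge0$,
$$\log\mathbb Ee^{\lambda F(H_t)}\le\lambda\,\mathbb EF(H_{te^{\chi\lambda}}).$$

*Proof.* Let $Z(v,t)=\mathbb Ee^{vF(H_t)}$ for $v\ge0$. By Lemma 2, $0\le\chi\nabla_{a,s}F\le1$ and $\chi\nabla_{a,s}e^{vF}\ge0$. Hence (5) and (4) give
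$$\partial_vZ-Z\,\mathbb EF(H_t)=\operatorname{Cov}(F,e^{vF})\le\int_0^t\sum_a\mathbb E[\chi\nabla_{a,s}e^{vF}]\,ds=\chi t\,\partial_tZ.$$
Along the curve $t(v)=te^{\chi(\lambda-v)}$, for $0\le v\le\lambda$, it follows that
$$\frac d{dv}\log Z(v,t(v))\le\mathbb EF(H_{t(v)})\le\mathbb EF(H_{te^{\chi\lambda}}).$$
The last step holds because $\chi F(H_s)$ is nondecreasing in $s$. Integrate, using $Z(0,\cdot)=1$. ∎

Take $\chi=-1$ and use (3). For $t\le1$, $f:\mathbb Z_n\to[0,1]$ and $\lambda\ge0$, we obtain
$$\log\mathbb E\exp\Big(\lambda\sum_{y\in H_t}f(y)\Big)\le\lambda(\rho(t)+\lambda)\sum_yf(y).\tag{8}$$

## 3. A transference theorem

For signed measures on a finite set $\Omega$, write
$$\sigma(f)=\sum_xf(x)\sigma(x),\qquad G(\sigma,\sigma')=\sum_{x,y}G(x,y)\sigma(x)\sigma'(y).$$

**Theorem 5.** Let $\mu$ be the uniform probability measure on a finite set $\Omega$. Let $\nu$ be a random nonnegative measure on $\Omega$ such that
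$$\mathbb Ee^{\lambda\nu(f)}\le e^{2\lambda^2\mu(f)}\qquad\text{for all }\lambda\ge1\text{ and }f:\Omega\to[0,1].\tag{9}$$
Let $G:\Omega^2\to[-1,1]$ be symmetric, and let $0<\eta\le1$. Suppose that $|G(\sigma,\sigma)|\le\eta$ whenever $0\le\sigma\le\mu$. Then
$$\mathbb E|G(\nu,\nu)|\le C\eta^{1/22},$$
where $C$ is absolute. In particular, the bound does not depend on $|\Omega|$.

*Proof.* **Step 1: normalization.** Put $M=\max(1,\nu(\Omega))$ and $\bar\nu=\nu/M$. Then $\bar\nu$ also satisfies (9), and $|G(\bar\nu,\bar\nu)|\le1$. Taking $f=1$ and $\lambda=1$ in (9) shows that $\mathbb EM^4\le C$. By Cauchy–Schwarz,
$$\mathbb E|G(\nu,\nu)|\le C\big(\mathbb E|G(\bar\nu,\bar\nu)|\big)^{1/2}.$$
So it suffices to assume that $\nu(\Omega)\le1$ always, and to prove the bound $C\eta^{1/11}$.

**Step 2: dense models.** For $K\ge1$, define the compact convex sets
$$\mathcal P(K)=\{\sigma:0\le\sigma\le K\mu,\ \sigma(\Omega)\le1\},\qquad \mathcal S(K)=\{\sigma\text{ signed}:|\sigma|\in\mathcal P(K)\}.$$
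We claim the following for every integer $h\ge h_*$, where $h_*$ is an absolute constant. With probability at least $1-1/h$, there is $\nu_h\in\mathcal P(2h^5)$ such that
$$|G(\nu-\nu_h,\sigma)|\le5/h\qquad\text{for all }\sigma\in\mathcal S(e^h).\tag{10}$$

Put $j=h^3$ and $\lambda=h^5$. For $z=((x_i,\chi_i))_{i=1}^j\in(\Omega\times\{\pm1\})^j$ and $q\in\{1/h,2/h,\dots,(h+2)/h\}$, define
$$\Phi_z(y)=\frac1j\sum_{i=1}^j\chi_iG(x_i,y),\qquad f_{z,q}=(\Phi_z-q)_+.$$
Each $f_{z,q}$ takes values in $[0,1]$. Let $\pi_0$ be uniform on $\Omega\times\{\pm1\}$. By (9) and Markov's inequality, with probability at least $1-1/h$ the measure $\nu$ satisfies
$$\sum_q\mathbb E_{z\sim\pi_0^j}\exp\big(\lambda\nu(f_{z,q})-2\lambda^2\mu(f_{z,q})\big)\le h(h+2).\tag{11}$$
Fix such a $\nu$. The rest of this step is deterministic.

Given $\sigma\in\mathcal S(e^h)$ with positive and negative parts $\sigma^\pm$, put $\Phi(y)=\sum_xG(x,y)\sigma(x)$. Define a probability measure by
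$$\pi(x,\pm1)=\sigma^\pm(x)+\tfrac12(1-|\sigma|(\Omega))\mu(x).$$
Then $\pi\le3e^h\pi_0$. Write $\mathbb E_z$ for expectation over $z\sim\pi^j$, so that $\mathbb E_z\Phi_z=\Phi$. By Jensen's inequality and (11), for every $q$,
$$\lambda\,\mathbb E_z\nu(f_{z,q})-2\lambda^2\,\mathbb E_z\mu(f_{z,q})\le\log\big((3e^h)^jh(h+2)\big)\le2h^4.$$
Dividing by $\lambda$ gives
$$\mathbb E_z\nu(f_{z,q})\le2h^5\,\mathbb E_z\mu(f_{z,q})+2/h.\tag{12}$$

For $v\in[0,1]$, choose a grid point $q\in[v+1/h,v+2/h]$. Hoeffding's inequality gives $\Pr_z[\Phi_z(y)>\Phi(y)+1/h]\le e^{-h/2}$ for each $y$. Together with Jensen's inequality, this yields the pointwise bounds
$$(\Phi-q)_+\le\mathbb E_zf_{z,q}\le(\Phi-v)_++e^{-h/2}.$$
Using $\nu(\Omega)\le1$ and (12), and taking $h_*$ large, we get
$$\nu(\Phi)\le q+\nu((\Phi-q)_+)\le v+2h^5\mu((\Phi-v)_+)+5/h.$$
Since $\Phi\le1$, linear programming duality gives
$$\min_{0\le v\le1}\big[v+2h^5\mu((\Phi-v)_+)\big]=\max_{\nu'\in\mathcal P(2h^5)}\nu'(\Phi).$$
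Here $v$ is the multiplier of the constraint $\nu'(\Omega)\le1$. We have shown that
$$\max_{\sigma\in\mathcal S(e^h)}\ \min_{\nu'\in\mathcal P(2h^5)}G(\nu-\nu',\sigma)\le5/h.$$
The minimax theorem allows us to exchange the maximum and minimum. As $\mathcal S(e^h)$ is closed under negation, (10) follows.

**Step 3: chaining.** Enlarge $h_*$ so that $2(2h)^5\le e^h$ for all $h\ge h_*$. Fix $h\ge h_*$ and put $h_i=2^ih$. With probability at least $1-2/h$, the models $\nu^i=\nu_{h_i}$ exist for all $i\ge0$. Assume that they do.

Both $\nu^i$ and $\nu^{i+1}$ lie in $\mathcal S(e^{h_i})$. By symmetry of $G$ and (10), applied at $h_i$ and $h_{i+1}$,
$$|G(\nu^{i+1},\nu^{i+1})-G(\nu^i,\nu^i)|=|G(\nu^{i+1}-\nu^i,\nu^{i+1}+\nu^i)|\le20/h_i.$$
Once $e^{h_i}\ge|\Omega|$, we also have $\nu\in\mathcal S(e^{h_i})$, and hence $|G(\nu,\nu)-G(\nu^i,\nu^i)|\le10/h_i$. Summing these errors and using $0\le\nu^0\le2h^5\mu$ gives
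$$|G(\nu,\nu)|\le|G(\nu^0,\nu^0)|+40/h\le4h^{10}\eta+40/h.$$
On the exceptional event, $|G(\nu,\nu)|\le1$. Thus $\mathbb E|G(\nu,\nu)|\le4h^{10}\eta+42/h$. Take $h=\max(h_*,\lceil\eta^{-1/11}\rceil)$. ∎

We now apply the theorem to the free slots. For finitely supported $g:\mathbb Z\to\mathbb R$, write
$$\hat g(\xi)=\sum_dg(d)e^{-2\pi i\xi d},\qquad\langle c,g\rangle=\sum_{d\in\mathbb Z}c(d\bmod n)g(d).$$

**Corollary 6.** Let $0<t\le1$ and $1\le k\le L$, and suppose that $u=\rho(t)k\ge1$. Let $\ell\ge0$ and $M\ge1$. If $g$ is even, $|g|\le M$, and $g$ is supported on $\ell<|d|\le4r(k)$, then
$$|\langle c,g\rangle|\le CM\,u^{1/2}\zeta(\ell)^{3/4}\left(\frac{\|\hat g\|_\infty}{k^2}\right)^{\theta},\qquad\theta=\frac1{88}.$$

*Proof.* By scaling we may take $M=1$, and we may assume $g\ne0$. Put $\rho=\rho(t)$, $W=4r(k)$ and $N=3W$. Let
$$I=\{0,\dots,W-1\},\qquad\Omega=\{-W,\dots,2W-1\}.$$
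The $N$ integers of $\Omega$ represent distinct slots, and $k^2\le N\le Ck^2$.

Let $\nu$ give mass $1/(\rho N)$ to each free slot in $\Omega$. For $\lambda\ge1$ and $f:\Omega\to[0,1]$, (8) gives
$$\log\mathbb Ee^{\lambda\nu(f)}\le\Big(\lambda+\frac{\lambda^2}{\rho^2N}\Big)\mu(f)\le2\lambda^2\mu(f).$$
So (9) holds. Set
$$G(x,y)=\tfrac12g(x-y)\big(1_I(x)+1_I(y)\big),\qquad\eta=\|\hat g\|_\infty/N\le1.$$
If $\sigma=f\mu$ with $0\le f\le1$, Plancherel's identity gives
$$|G(\sigma,\sigma)|=N^{-2}\Big|\sum_{x\in I,\ y\in\Omega}g(x-y)f(x)f(y)\Big|\le\eta.$$
On the other hand, $x+[-W,W]\subseteq\Omega$ for every $x\in I$. Therefore
$$\mathbb EG(\nu,\nu)=\frac W{(\rho N)^2}\big(\langle c,g\rangle+\rho^2\hat g(0)\big).$$
Theorem 5 now yields
$$|\langle c,g\rangle|\le C\rho^2N\eta^{1/22}+\rho^2N\eta\le Cu^2\big(\|\hat g\|_\infty/k^2\big)^{1/22}.$$
Since $c\ge0$ and $2W<n$, we also have $|\langle c,g\rangle|\le\zeta(\ell)$. Take the geometric mean of these two bounds with weights $1/4$ and $3/4$. ∎

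## 4. Covariances along a quadratic sequence

Write $\Sigma_k(\ell)=\sum_{d>\ell}c(d)R_k(d)$.

**Proposition 7.** Let $0<t\le1$ and $1\le k\le L$, and suppose that $u=\rho(t)k\ge1$. For every $\ell\ge0$,
$$\Sigma_k(\ell)\le Cu^{1/2}\zeta(\ell/4)^{3/4}.$$

*Proof.* Put $\Gamma=u^{1/2}\zeta(\ell/4)^{3/4}$. In this proof $D,Q,Q'$ range over $1,2,4,\dots$.

**Step 1: reduction to divisor counts.** If $d=r(i)-r(j)$ with $0\le j<i<k$, then
$$2d=(i-j)\big(\alpha(i+j)+\beta\big).$$
At least one factor is even, since $\alpha\equiv\beta\pmod2$. Halve the first factor if it is even, and otherwise halve the second. This writes $d$ as a product of two positive integers, each at most $C_0k$, where $C_0=2\alpha+\beta$. Each ordered factorization arises from at most two pairs $(i,j)$. Counting by the smaller factor gives
$$R_k(d)\le4\,\#\{a:a\mid d,\ d/(C_0k)\le a\le\sqrt d\}.\tag{13}$$

Define $\tau_Q(d)=\#\{a:Q\le a<2Q,\ a\mid d\}$ and $\tau_{1/2}=0$. Let $\Delta_M(d)=(1-|d|/M)_+$, and put
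$$w_D=2\Delta_{2D}-3\Delta_D+\Delta_{D/2}.$$
The function $w_D$ is even, takes values in $[0,1]$, and is supported on $D/2<|d|<2D$. Also $\sum_Dw_D(d)=1$ for every integer $d\ne0$. By (13) and $c\ge0$,
$$\Sigma_k(\ell)\le4\sum_{\ell/2<D<2r(k)}\ \ \sum_{D/(4C_0k)<Q'\le\sqrt{2D}}\langle c,w_D\tau_{Q'}\rangle.\tag{14}$$
The inner sum has at most $C\log(2+k^2/D)$ terms. We will show that each term satisfies
$$\langle c,w_D\tau_{Q'}\rangle\le C\,\Gamma\,(D/k^2)^\theta.\tag{15}$$
This suffices, because the sum of $(D/k^2)^\theta\log(2+k^2/D)$ over dyadic $D\le Ck^2$ is bounded.

Fix $D$ and $Q'$ as in (14). We telescope:
$$w_D\tau_{Q'}=\sum_{Q\le Q'}g_Q,\qquad g_Q=w_D\cdot(\tau_Q-\tau_{Q/2}).$$
Every $Q$ in this sum satisfies $Q^2\le2D$.

**Step 2: a Fourier bound.** We claim that
$$\|\hat g_Q\|_\infty\le CD/Q.\tag{16}$$
Expand $1_{a\mid d}=a^{-1}\sum_{b=0}^{a-1}e^{2\pi ibd/a}$. In the resulting expansion of $\tau_Q$, a frequency with reduced denominator $q$ has coefficient $S(Q/q)/q$, where
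$$S(x)=\sum_{x\le j<2x}\frac1j=\log2+O(1/x)\qquad\text{uniformly for }x>0.$$
The terms $(\log 2)/q$ cancel in $\tau_Q-\tau_{Q/2}$, so all its coefficients are $O(1/Q)$. Its frequencies have denominators less than $2Q$. They are therefore separated modulo $1$ by at least $1/(4Q^2)\ge1/(8D)$.

For a positive integer $M$, we have $\hat\Delta_M(\xi)=M^{-1}(\sin\pi M\xi/\sin\pi\xi)^2$. Also $\Delta_{1/2}=\Delta_1$ on $\mathbb Z$. Hence
$$|\hat w_D(\xi)|\le\frac{CD}{(1+D\|\xi\|)^2},$$
where $\|\xi\|$ is the distance to the nearest integer. The sum of this bound over any $1/(8D)$-separated set is at most $CD$. This proves (16).

**Step 3: a moment bound.** For $d\ne0$, we have $|g_Q(d)|\le\#\{a<2Q:a\mid d\}$. For any fixed positive integer $p$, it follows that
$$\sum_d|g_Q(d)|^p\le\sum_{1\le a_1,\dots,a_p<2Q}\frac{4D}{\operatorname{lcm}(a_1,\dots,a_p)}\le4D\sum_{j\le(2Q)^p}\frac{\tau(j)^p}{j}\le C_pDQ.\tag{17}$$
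The last step uses $\tau(j)^p\le C_pj^{1/p}$.

**Step 4: splitting into bounded pieces.** Take $M=Q^{\theta/2}$ and $p=1+4/\theta=353$, so that $M^{p-1}=Q^2$. Write $g_Q=\sum_{i\ge0}g_{Q,i}$, where
$$g_{Q,0}=g_Q1_{|g_Q|\le M},\qquad g_{Q,i}=g_Q1_{2^{i-1}M<|g_Q|\le2^iM}\quad(i\ge1).$$
For $i\ge1$, (17) gives $\sum_d|g_{Q,i}(d)|\le C(2^{i-1}M)^{1-p}DQ$. Thus
$$\|\hat g_{Q,i}\|_\infty\le C\,2^{-i(p-1)}D/Q.$$
Subtracting these pieces from $g_Q$ and using (16) gives the same bound for $i=0$.

Each $g_{Q,i}$ is even, is bounded by $2^iM$, and is supported on $\ell/4<|d|<4r(k)$. By Corollary 6,
$$|\langle c,g_{Q,i}\rangle|\le C\,\Gamma\,2^iQ^{\theta/2}\left(\frac{2^{-i(p-1)}D}{Qk^2}\right)^\theta=C\,\Gamma\,2^{-3i}Q^{-\theta/2}(D/k^2)^\theta.$$
Summing over $i\ge0$ and dyadic $Q$ proves (15). ∎

## 5. The tail bound in the Poisson table

We split the probe sequence into well-separated blocks. The decoupling below is in the style of Newman's inequality for associated variables [New80]. A related inequality is used in [Hu+26b].

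**Lemma 8.** Let $b$ be a positive integer, $0<t\le1$, and $2b\le k\le L$. Suppose that $u=\rho(t)k\ge1$, and put $\ell_k=k^2/(32b^2)$. Then
$$\Pr[J_t\ge k]\le C_b\big(u^{-b}+u^{-2}\,\Sigma_k(\ell_k)\big).$$

*Proof.* Let $\rho=\rho(t)$ and $w=\lfloor k/(2b)\rfloor\ge k/(4b)$. For $0\le v<b$, set
$$B_v=\{r(i):2vw\le i<(2v+1)w\},\qquad N_v=|H_t\cap B_v|,\qquad F_v=\Big(1-\frac{N_v}{\rho w}\Big)_+^2.$$
We have $\mathbb EN_v=\rho w$. By Proposition 7 and Lemma 3(a),
$$\operatorname{Var}N_v\le\rho w+2\Sigma_k(0)\le Cu.$$
Hence $\mathbb EF_v\le\operatorname{Var}N_v/(\rho w)^2\le C_b/u$.

Each $F_v$ lies in $[0,1]$, and all of them equal $1$ when $J_t\ge k$. Therefore
$$\Pr[J_t\ge k]\le\mathbb E\prod_vF_v\le\prod_v\mathbb EF_v+\sum_v\Big|\operatorname{Cov}\Big(F_v,\prod_{v'<v}F_{v'}\Big)\Big|.$$
The blocks are disjoint. So filling one slot changes either argument of each covariance by at most $2/(\rho w)\le8b/u$. Offsets in different blocks differ by more than $w^2/2\ge\ell_k$. By Lemma 3(c), the sum of the covariance terms is at most $(8b/u)^2\Sigma_k(\ell_k)$. ∎

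**Proposition 9.** For $0<t\le1$ and all $k\ge1$,
$$\Pr[J_t\ge k]\le C(\rho(t)k)^{-3}.$$
In particular, $\mathbb EJ_t\le C/\rho(t)$.

*Proof.* Let $\rho=\rho(t)$, $u=\rho k$, and $m_2=\rho^2\,\mathbb EJ_t^2$. The last quantity is finite because $J_t\le L$.

Take $b=3$. Lemma 3(b) gives $\zeta(\ell_k/4)\le Cm_2/u^2$. If $6\le k\le L$ and $u\ge1$, then Lemma 8 and Proposition 7 give
$$\Pr[J_t\ge k]\le C\big(u^{-3}+u^{-3/2}(m_2/u^2)^{3/4}\big)=C(1+m_2^{3/4})u^{-3}.\tag{18}$$
After enlarging $C$, this holds for every $k\ge1$: it is trivial if $u\le6$, and the left side is zero if $k>L$.

Now use $\mathbb EJ_t^2\le\sum_{k\ge1}2k\Pr[J_t\ge k]$. Bound the probability by $1$ for $k\le1/\rho$, and by (18) otherwise. This gives $m_2\le C(1+m_2^{3/4})$, and hence $m_2\le C$. Substitute into (18). ∎

## 6. Removing the cutoff

Fix $0<\delta<1/2$ and $A\ge1$. Constants may now depend on $\delta$ and $A$, and $n$ is assumed sufficiently large. For $n^{-1/2+\delta}\le\varepsilon\le1$, choose
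$$L=\lceil n^{\delta/2}/\varepsilon\rceil,\qquad t=1-\varepsilon/2.$$
Then $100\,r(L)\le n$, so all the preceding results apply. By (13) and the divisor bound,
$$R:=\max_{d\ge1}R_L(d)=n^{o(1)}.$$
Call a quantity *negligible* if it is $O(n^{-B})$ for every fixed $B$, uniformly in $\varepsilon$ and in the time parameters.

**Lemma 10.** Put $\Lambda=2R\log^3n$. Add a key with hash $0$ at any time $s\le t$, and let $V_s$ be the number of moves by time $t$, as defined in the proof of Lemma 2. Then $\Pr[V_s>3\Lambda]$ is negligible.

*Proof.* For a slot $y$, let $F_y(H)$ count the indices $0\le i<L$ such that all the slots $y-r(i)+r(j)$, for $0\le j<i$, lie outside $H$. If $y$ is free, then $F_y$ is exactly the rate at which it gets filled.

Filling one slot increases $F_y$ by an amount in $[0,R]$, because all differences $r(i)-r(j)$ here lie strictly between $0$ and $n$. By translation invariance, Proposition 9 and (3), for $0<v<1$,
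$$\mathbb EF_y(H_v)=\sum_{i=0}^{L-1}\Pr[J_v\ge i]\le\frac C{1-v}.$$
For $0<x<1$, apply Lemma 4 to $F_y/R$ at time $1-x$, with $\chi=1$ and $\lambda=x/4$. Since $(1-x)e^{x/4}\le1-x/2$, we get
$$\mathbb E\exp\big(xF_y(H_{1-x})/(4R)\big)\le C.$$
So $\Pr[F_y(H_{1-x})>R\log^2n/x]$ is negligible.

Take a union bound over all $y$ and all $x\in\{\varepsilon/2,\varepsilon,2\varepsilon,\dots\}\cap(0,1)$. Since $F_y(H_v)$ is nondecreasing in $v$, except with negligible probability we have
$$F_y(H_v)\le\frac{2R\log^2n}{1-v}\qquad\text{for all }y\text{ and all }0<v\le t.\tag{19}$$

Moves occur at rate $F_y(H_{v-})$, where $y$ is the current discrepancy. Let $\widetilde V$ count only those moves that occur while this rate is at most the right side of (19). That right side has integral at most $\Lambda$ over $[0,t]$. Hence $\widetilde V$ is stochastically dominated by a Poisson variable of mean $\Lambda$, and $\Pr[\widetilde V>3\Lambda]\le e^{-\Lambda}$. Finally, $V_s=\widetilde V$ whenever (19) holds. ∎

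**Lemma 11.** $\Pr[J_t=L]\le3n^{-A}$.

*Proof.* Put $i_*=\lceil2A/\delta\rceil$ and $\gamma=\delta/(20i_*)$. For $0\le i\le i_*$, define
$$k_i=\lceil Ln^{-i\gamma}\rceil,\qquad p_i=\Pr[J_t\ge k_i].$$
Then $L/k_i\le n^{\delta/20}$ and $u_i:=\rho(t)k_i\ge\frac12n^{9\delta/20}$. Fix an integer $b$ with $9\delta b/20>A+1$.

Let $i<i_*$ and $\ell=k_i^2/(32b^2)$. Define $\phi(j)=(r(j)-r(k_{i+1}))_+$, so that $r=\min(r,r(k_{i+1}))+\phi$. Only the added key and the $V_s$ keys involved in moves contribute to $X_s$. Thus
$$X_s\le(V_s+1)\,r(k_{i+1})+\nabla_{0,s}\Psi_\phi.$$
Since $\Lambda=n^{o(1)}$ and $k_{i+1}\le2n^{-\gamma}k_i$, we have $(3\Lambda+1)r(k_{i+1})\le\ell/2$. By Lemma 2, $\nabla_{0,s}\Psi_\phi\ge0$. By (6),
$$\int_0^t\mathbb E\nabla_{0,s}\Psi_\phi\,ds\le r(L)p_{i+1}.$$
Lemma 3(b), Lemma 10 and Markov's inequality now give
$$\zeta(\ell)\le\text{negligible}+\frac{4r(L)}{\ell}p_{i+1}\le\text{negligible}+Cn^{\delta/10}p_{i+1}.$$
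Apply Lemma 8 with the simple bound $\Sigma_{k_i}(\ell)\le R\,\zeta(\ell)$. For large $n$,
$$p_i\le n^{-A}+CR\,n^{-9\delta/10+\delta/10}p_{i+1}\le n^{-A}+n^{-\delta/2}p_{i+1}.$$
Iterating gives $p_0\le2n^{-A}+n^{-i_*\delta/2}\le3n^{-A}$. ∎

**Proof of Theorem 1.** Since $T\le2n$, bounded values of $n$ can be absorbed into the constants.

Build the actual table from the hashes of the first $m$ Poisson arrivals. Give the next key an independent uniform hash, and let $J$ be the index it would receive in the Poisson table at time $t$. Then $J$ has the law of $J_t$. Consider three bad events.

- Fewer than $m$ keys arrive by time $t$. The number of arrivals is Poisson with mean $m+\varepsilon n/2\le n$. So this has probability at most $e^{-\varepsilon^2n/8}$, which is negligible.
- Some key is discarded by time $t$. By Lemma 11 and monotonicity of $J_s$, the expected number of discards is $n\int_0^t\Pr[J_s=L]\,ds\le3n^{1-A}$.
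- $J=L$. This has probability at most $3n^{-A}$.

If none occurs, the first $m$ insertions are identical in the two tables, and the free set of the actual table contains $H_t$. Then $T\le J+1$, and each of the first $m+1$ insertions uses at most $L\le n^\delta/\varepsilon$ probes. As $A$ is arbitrary, this proves the high-probability statement.

Now take $A=4$. By Proposition 9 and $\rho(t)\ge\varepsilon/2$,
$$\Pr[T>k]\le\Pr[J_t\ge k]+Cn^{-3}\le C(\varepsilon k)^{-3}\qquad(1\le k\le2n).$$
For larger $k$ the left side is zero. This proves (1), and summing the tail gives both upper bounds in (2).

For the lower bound, each of the first $n$ probes finds a free slot with probability exactly $\varepsilon$. Thus $\Pr[T>k]\ge(1-\varepsilon k)_+$, and
$$\mathbb ET\ge\sum_{k\ge0}(1-\varepsilon k)_+\ge\frac1{2\varepsilon}.\qquad∎$$

## 7. What remains open

Theorem 1 does not cover $\varepsilon\le n^{-1/2+o(1)}$, the regime in which the first $1/\varepsilon$ probes begin to wrap around the table. It does not identify the leading constant or give an exponential tail. The proof also uses fully random hashing, so the question in [GPW26b] about limited independence remains open.

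## References

[CS10] E. Croot and O. Sisask. A probabilistic technique for finding almost-periods of convolutions. *Geom. Funct. Anal.* 20, 2010.

[Gow10] W. T. Gowers. Decompositions, approximate structure, transference, and the Hahn–Banach theorem. *Bull. London Math. Soc.* 42, 2010.

[GPW26a] Y. Guo, S. Pettie and C. Wan. A simple analysis of quadratic probing and other open addressing schemes. arXiv:2608.08013.

[GPW26b] Y. Guo, S. Pettie and C. Wan. A sharp analysis of fixed offset hash tables. arXiv:2610.31363.

[GT08] B. Green and T. Tao. The primes contain arbitrarily long arithmetic progressions. *Ann. of Math.* 167, 2008.

[HD72] F. R. A. Hopgood and J. Davenport. The quadratic hash method when the table size is a power of 2. *Computer Journal* 15, 1972.

[Hu+26a] Y. Hu, W. Kuszmaul, J. Liang, S. Walzer, H. Yu and R. Zhou. Quadratic probing revisited: smoothed analysis and the fall of Robin Hood. arXiv:2607.13247.

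[Hu+26b] Y. Hu, W. Kuszmaul, J. Liang, S. Walzer, H. Yu and R. Zhou. Quadratic probing insertions are $\varepsilon^{-(1+o(1))}$ time. arXiv:2608.28512.

[Knu63] D. E. Knuth. Notes on "open" addressing. Unpublished memorandum, 1963.

[KX24] W. Kuszmaul and Z. Xi. Towards an analysis of quadratic probing. *ICALP*, 2024.

[LP11] G. Last and M. D. Penrose. Poisson process Fock space representation, chaos expansion and covariance inequalities. *Probab. Theory Related Fields* 150, 2011. arXiv:0909.3205.

[Mau68] W. D. Maurer. An improved hash code for scatter storage. *Comm. ACM* 11, 1968.

[New80] C. M. Newman. Normal fluctuations and the FKG inequalities. *Comm. Math. Phys.* 74, 1980.

[RTTV08] O. Reingold, L. Trevisan, M. Tulsiani and S. Vadhan. Dense subsets of pseudorandom sets. *FOCS*, 2008.

[Yao85] A. C. Yao. Uniform hashing is optimal. *J. ACM* 32, 1985.

[Zam26] O. Zamir. Preprint on locality in open addressing, 2026, as cited in [GPW26b] and [Hu+26b].
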